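\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
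\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}

\title[Deformation Classes of Principal Bundles on Surfaces]{Deformation Classes of Principal Bundles \\ on Smooth Projective Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group and $S$ a smooth complex projective surface. This paper proves that a topological $G$-bundle on $S$ with algebraic first Chern class has an algebraic structure, unique up to deformation. In particular, if $G$ is simple and simply connected then the connected components of the stack of $G$-bundles are indexed by the instanton number. The main step turns a rational reduction to a Borel subgroup into an everywhere defined reduction to a small parabolic subgroup. An example shows that uniqueness can fail when the first Chern class is not algebraic.
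\end{abstract}

\maketitle
\setcounter{secnumdepth}{2}
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

On a smooth projective curve, the only deformation invariant of a principal $G$-bundle is its topological type. That is, the stack $\Bun_G$ has one connected component for each element of $\pi_1G$, by the work of Ramanathan \cite{ram} and Drinfeld and Simpson \cite{ds}. On a surface there are strong results for stable vector bundles with large second Chern class \cite{gl,og}. The full stack is much less well behaved. Str\o mme \cite{str} showed that, even for rank 2 bundles on $\PP^2$, a single topological type can give many irreducible components.

This paper determines the connected components of $\Bun_G(S)$ with algebraic first Chern class, for any surface $S$ and any connected reductive group $G$. The argument for curves rests on a reduction to a Borel subgroup, and on a surface such a reduction has base points. In \S2 I show how to separate these points and push them along the Dynkin diagram until they all sit at one long root. This leaves a problem about rank 2 bundles, which is solved in \S3 by an explicit monad. The two steps are combined in \S4.

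The outcome is the following. Here $c_1$ is the characteristic class in $H^2(S,\pi_1G)$.

\begin{thm}\label{main}
Let $S$ be a smooth complex projective surface and $G$ a connected reductive group. Let $\xi$ be a topological $G$-bundle on $S$ with $c_1(\xi)\in\NS(S)\otimes\pi_1G$. Then
\begin{enumerate}
\item there is an algebraic $G$-bundle of topological type $\xi$,
\item any two such bundles are deformation equivalent.
\end{enumerate}
In particular, $\pi_0\Bun_G(S)\cong\ZZ$ if $G$ is simple and simply connected.
\end{thm}

No stability condition or bound on the characteristic numbers is imposed. The condition on $c_1$ holds for every algebraic $G$-bundle if the derived group of $G$ is simply connected, or if $\Br(S)=0$. It cannot be omitted in general (Proposition \ref{example}). Theorem \ref{precise} gives the numerical form of the result, and Corollary \ref{sections} determines which flag bundles always have a regular section.

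\section{Preliminaries}

We work over $\CC$. The surface $S$ is smooth, projective and connected, with function field $K$ and a fixed ample line bundle $\sO(1)$. Bundles are algebraic unless stated otherwise. If $E$ is a $G$-bundle and $V$ a representation, $E(V)$ is the associated vector bundle.

\subsection{Reductive groups}\label{groups} \

Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with simple roots $\alpha_i$ for $i\in I$. In a simply laced component of the Dynkin diagram every root counts as long. For $Q\subset I$, let $P_Q\supset B$ be the parabolic subgroup whose Levi factor $M_Q$ has simple roots $Q$.

Suppose that the derived group $G^\der$ is simply connected. Then so is each $M_Q^\der$. We can choose characters $\varpi_i$ of $T$ with $\langle\varpi_i,\alpha_k^\vee\rangle=\delta_{ik}$, and the character group of $M_Q$ is
\begin{equation}\label{chars}
X^*(M_Q)=X^*(G)\oplus\bigoplus_{i\notin Q}\ZZ\varpi_i.
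\end{equation}
Write $V_\lambda$ for the irreducible representation of highest weight $\lambda$, and $V_i=V_{\varpi_i}$. The highest weight lines give a closed embedding
\begin{equation}\label{pluecker}
G/P_Q\hookrightarrow\prod_{i\notin Q}\PP(V_i).
\end{equation}

Throughout, $J\subset I$ consists of \emph{one long simple root from each component} of the Dynkin diagram. Any such choice is allowed. For $j\in J$, write $\frakg_j$ for the simple factor of the Lie algebra that has $\alpha_j$ as a root.

\subsection{Topological types}\label{top} \

A topological $G$-bundle $\xi$ has invariants
\[ c_1(\xi)\in H^2(S,\pi_1G),\qquad q_j(\xi)=\int_Sc_2\big(\xi(\frakg_j)\big)\quad(j\in J). \]
The group $\NS(S)$ is a direct summand of $H^2(S,\ZZ)$, so $\NS(S)\otimes\pi_1G$ is a subgroup of $H^2(S,\pi_1G)$. We call its elements \emph{algebraic}. As $\pi_1T\to\pi_1G$ is surjective, every algebraic class is $c_1$ of a bundle induced from an algebraic $T$-bundle.

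A bundle can be \emph{reglued} along the boundary of a small ball in $S$ by any element of $\pi_3G$. We use two standard facts.
\begin{enumerate}
\item[(T1)] Two topological bundles with the same $c_1$ differ by a regluing. This follows from obstruction theory, because $\pi_2G=0$.
\item[(T2)] The group $\pi_3G$ is free abelian, with a basis given by the root subgroups $\SL_2\to G$ for $j\in J$. A short root subgroup gives twice a generator, or three times a generator in type $G_2$. (See \cite{bs}.)
\end{enumerate}
In particular $\pi_3M_J\to\pi_3G$ is an isomorphism. If $G$ is simple and simply connected, topological bundles are classified by their \emph{instanton number}, the integral of the generator of $H^4(BG,\ZZ)$.

\subsection{Deformation equivalence} \

\begin{defn}
\emph{Deformation equivalence}, written $E\sim E'$, is the equivalence relation generated by being two fibres of a $G$-bundle on $S\times U$, with $U$ a connected variety.
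\end{defn}

The equivalence classes are the connected components of $\Bun_G(S)$. The following degeneration is well known.

\begin{lem}\label{levi}
A $G$-bundle with a reduction to $P_Q$ is deformation equivalent to the $G$-bundle induced from the associated $M_Q$-bundle.
\end{lem}

\begin{proof}
Conjugation by a suitable central cocharacter of $M_Q$ extends to a family of homomorphisms $P_Q\to P_Q$ over $\Aa^1$. It is the identity at $1$ and the projection to $M_Q$ at $0$. Extend the structure group along this family.
\end{proof}

\subsubsection{Known results.} \

For vector bundles, the existence statement in Theorem \ref{main} goes back to Schwarzenberger \cite{schw}. Str\o mme \cite{str} studies deformations between rank 2 bundles on $\PP^2$ of different degrees of instability. Using this, Asok, Kebekus and Wendt \cite{akw} connect a $\PP^1$-bundle on $\PP^2$ to a split one whenever the characteristic classes allow it.

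On an arbitrary surface, Gieseker and Li \cite{gl} and O'Grady \cite{og} prove that moduli spaces of stable vector bundles are irreducible for $c_2\gg0$, and Lieblich \cite{lieb} proves a version for twisted sheaves. For semisimple groups, Balaji \cite{bal} constructs stable bundles with large characteristic classes.

\subsection{Generic triviality} \

The one deep input to Theorem \ref{main} is Serre's Conjecture II for the field $K$. Its proof, the work of many people, was completed by de Jong, He and Starr.

\begin{thm}[\cite{djhs}]\label{serre}
If $H$ is a simply connected semisimple complex group then every $H$-torsor over $K$ is trivial.
\end{thm}

By Hilbert's Theorem 90, the same holds for any connected reductive $G$ with $G^\der$ simply connected.

\section{Base Points of Borel Reductions}

In this section $G^\der$ is simply connected and $E$ is a $G$-bundle on $S$. A \emph{rational reduction} is a $K$-point $s$ of $E/B$. One exists by Theorem \ref{serre}, and it extends to a section outside a finite set. Our goal is to change $s$ until its image in $E/P_J$ is regular everywhere.

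\subsection{The cocharacter of a base point} \

We use the Pl\"ucker description of $s$, as in Drinfeld's theory of quasimaps (see \cite{bfg}). For each dominant weight $\lambda$, the reduction gives a line in the generic fibre of $E(V_\lambda)$. Its saturation
\[ L_\lambda\subset E(V_\lambda) \]
is reflexive of rank 1, hence invertible, and the inclusion vanishes at finitely many points. Conversely, an invertible subsheaf whose inclusion has finitely many zeroes is saturated.

Put $L_i=L_{\varpi_i}$. Let $Z_i$ be the zero set of $L_i\to E(V_i)$, and let $d_i(x)$ be its order of vanishing at $x\in S$. (The order of a map of vector bundles is the least $\frakm_x$-adic order of its entries.) Define
\[ d(x)=\sum_{i\in I}d_i(x)\,\alpha_i^\vee. \]
By \eqref{pluecker}, the section of $E/P_Q$ induced by $s$ is regular at $x$ if $d_i(x)=0$ for all $i\notin Q$.

If $\lambda=\chi+\sum a_i\varpi_i$ with $\chi\in X^*(G)$ and $a_i\geq0$, then $V_\lambda$ is a summand of $\chi\otimes\bigotimes V_i^{\otimes a_i}$ and $L_\lambda=E(\chi)\otimes\bigotimes L_i^{a_i}$. Orders add under tensor product, so
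\begin{equation}\label{order}
L_\lambda\to E(V_\lambda)\text{ has order }\langle\lambda,d(x)\rangle\text{ at }x.
\end{equation}

\subsection{Changing the reduction}\label{moves} \

For $i\in Q$, let $W\subset V_i$ be the $P_Q$-submodule generated by a highest weight vector. It is the irreducible $M_Q$-module of highest weight $\varpi_i$. The reduction $s$ determines a corresponding saturated subsheaf
\[ L_i\subset\sW\subset E(V_i). \]
This sheaf is reflexive, hence locally free. It is a subbundle wherever the section of $E/P_Q$ is regular. We need three cases.
\begin{center}
\begin{tabular}{ccc}
$Q$ & $M_Q^\der$ & $W$ \\ \hline
$\{i\}$ & $\SL_2$ & $\CC^2$ \\
$\{i,j\}$, a single bond & $\SL_3$ & $\CC^3$ \\
$\{i,j\}$, a double bond with $\alpha_i$ short & $\Sp_4$ & $\CC^4$
\end{tabular}
\end{center}
In each case $M_Q(K)$ is transitive on the lines of $W\otimes K$. Therefore \emph{any} line in the generic fibre of $\sW$ comes from a rational reduction $s'$ with the same image as $s$ in $E/P_Q$. Passing from $s$ to $s'$ does not change $L_k\subset E(V_k)$ for $k\notin Q$.

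\begin{lem}\label{rankone}
For any $s$ and $i\in I$, there is a rational reduction $s'$ such that $L'_k=L_k$ for $k\neq i$ and, at every point with $d(x)\neq0$,
\[ d'_i(x)\leq d_i(x)\quad\text{and}\quad d'_i(x)\leq d_i(x)-\tfrac12\langle\alpha_i,d(x)\rangle. \]
\end{lem}

\begin{proof}
Take $Q=\{i\}$ and let $e(x)$ be the order of $\sW\to E(V_i)$. Since $L_i\subset\sW$, we have $e(x)\leq d_i(x)$. The line $\bigwedge^2W\subset\bigwedge^2V_i$ is $B$-stable of weight $2\varpi_i-\alpha_i$, so it is the highest weight line of an irreducible summand. Hence $\bigwedge^2\sW=L_{2\varpi_i-\alpha_i}$. The $2\times2$ minors of $\sW\to E(V_i)$ have order at least $2e(x)$, so \eqref{order} gives
\[ 2e(x)\leq 2d_i(x)-\langle\alpha_i,d(x)\rangle. \]

Choose $m$ with $\sW(m)$ globally generated and let $u$ be a general section. Then $u$ has finitely many zeroes, and so does the composite $\sO(-m)\to\sW\to E(V_i)$. Take its image as $L'_i$. At each of the finitely many points with $d(x)\neq0$, the leading term of $\sW\to E(V_i)$ is a nonzero linear map
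\[ \sW|_x\to E(V_i)|_x\otimes\frakm_x^{e(x)}/\frakm_x^{e(x)+1}, \]
and $u(x)$ is not in its kernel. Thus $d_i'(x)=e(x)$.
\end{proof}

\subsection{A normal form for the base locus} \

\begin{lem}\label{disjoint}
Any rational reduction can be replaced by one for which the sets $Z_i$ are pairwise disjoint. This can be done without changing any $L_k$ for which $Z_k=\emptyset$.
\end{lem}

\begin{proof}
Call a point \emph{mixed} if it lies in at least two of the $Z_i$. We induct on
\[ N=\sum_{x\text{ mixed}}\ \sum_{i\in I}d_i(x). \]
Suppose $x$ is mixed. For a positive definite Weyl invariant form we have
\[ 0<\big(d(x),d(x)\big)=\sum_id_i(x)\big(\alpha_i^\vee,d(x)\big). \]
So there is an $i$ with $d_i(x)>0$ and $\langle\alpha_i,d(x)\rangle>0$. Apply Lemma \ref{rankone} to this $i$. Then $d_i(x)$ drops, and no order increases at any old base point. Any new base point lies in $Z_i'$ alone, so it is not mixed. Therefore $N$ drops. Only $L_i$ has changed, and $Z_i$ was nonempty.
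\end{proof}

\subsection{Pushing along the Dynkin diagram} \

\begin{lem}\label{push}
Suppose that the $Z_k$ are pairwise disjoint. Let $i,j$ be joined by a single bond, or by a double bond with $\alpha_i$ short. Then for every $m\gg0$ there is a rational reduction with
\[ Z_i'=\emptyset,\qquad L_i'\cong\sO(-m),\qquad L'_k=L_k\ \text{ for }k\neq i,j. \]
\end{lem}

\begin{proof}
Take $Q=\{i,j\}$ in \S\ref{moves}. The map $\sW\to E(V_i)$ is nonzero on every fibre. At $x\notin Z_i$ this is because $L_i\subset\sW$. At $x\in Z_i$ all the other $d_k(x)$ vanish, so the section of $E/P_Q$ is regular and $\sW$ is a subbundle.

For $m\gg0$, the bundle $\sW(m)$ is globally generated of rank at least 3. A general section is therefore nowhere zero. It also avoids the kernel of $\sW\to E(V_i)$ at the finitely many points where there is one. So $\sO(-m)\to E(V_i)$ is nowhere zero, and we take its image as $L_i'$.
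\end{proof}

\begin{thm}\label{reduction}
Suppose $G^\der$ is simply connected. Any two $G$-bundles $E,E'$ have reductions to $P_J$ over the whole of $S$ such that, for each $i\notin J$, the line bundles associated to the character $\varpi_i$ are isomorphic.
\end{thm}

\begin{proof}
First suppose that there is no component of type $G_2$. Start from rational reductions of $E$ and $E'$, and treat the nodes $i\notin J$ in order of nonincreasing distance from $J$. Let $j$ be the neighbour of $i$ that is closer to $J$. If the bond between them is double then $\alpha_i$ is short, since $J$ consists of long roots. Apply Lemma \ref{disjoint} and then Lemma \ref{push} to both bundles, using the same $m$.

This makes $Z_i$ empty and $L_i\cong\sO(-m)$ for both. It does not disturb a node $k$ treated earlier, because $Z_k=\emptyset$ and $k\neq i,j$. At the end $Z_i=\emptyset$ for all $i\notin J$, so the sections of $E/P_J$ and $E'/P_J$ are regular.

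A factor of type $G_2$ has trivial centre, so it is a direct factor of $G$ and can be treated separately. Use $G_2\subset\Spin_7$, and let $V$ be their common 7-dimensional representation. The case $B_3$, with $J$ the middle node, gives nowhere vanishing isotropic maps $\sO(-m)\to E(V)$ and $\sO(-m)\to E'(V)$. The quadric of isotropic lines in $V$ is $G_2/P_J$, so these are the required reductions.
\end{proof}

\section{Deformation Classes of Bundles: Type $A_1$}

For rank 2 bundles the base points cannot be removed. Instead we degenerate the bundle so that a very negative subsheaf is replaced by a very positive one. After that the base points move freely.

Fix a line bundle $L$ and an integer $c$. For $m\gg0$, put
\[ A=\sO(-m),\qquad C=L(m),\qquad n=c-A\cdot C. \]
Then $n>0$, and $C\otimes A^{-1}$ is globally generated with no higher cohomology. All families in this section have determinant the pullback of $L$.

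\subsection{An irreducible family} \

The first lemma is the usual Serre construction.

\begin{lem}\label{family}
There exist locally free extensions
\begin{equation}\tag{$*$}\label{ext}
0\to C\to F\to\sI_Z\otimes A\to0
\end{equation}
with $Z$ a set of $n$ distinct points, and they are all deformation equivalent. They have $\det F\cong L$ and $c_2(F)=c$.
\end{lem}

\begin{proof}
Since $H^1$ and $H^2$ of $C\otimes A^{-1}$ vanish,
\[ \Ext^1(\sI_Z\otimes A,C)=H^0\big(\mathcal{E}xt^1(\sI_Z\otimes A,C)\big). \]
The sheaf on the right is a line bundle on $Z$, and an extension is locally free exactly when its class is nonzero at every point of $Z$. Ordered sets $Z$ with such a class form a $\GG_m^n$-bundle $U$ over the configuration space of $S$, so $U$ is irreducible.

The same computation applies to the universal subscheme $\sZ\subset S\times U_0$, for any affine open $U_0\subset U$, and is compatible with restriction to fibres. The tautological class thus gives a family over $U_0$. Any two nonempty $U_0$ meet, which proves the equivalence. The invariants are read off from \eqref{ext}.
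\end{proof}

\subsection{The degeneration} \

The complex below is a relative form of the null correlation monad. Degenerations of this kind on $\PP^2$ are studied in \cite{str}.

\begin{prop}\label{ranktwo}
Rank 2 bundles with determinant $L$ and $c_2=c$ exist, and any two are deformation equivalent with fixed determinant.
\end{prop}

\begin{proof}
By Lemma \ref{family}, it is enough to show that any such $F$ degenerates to an extension \eqref{ext} for all $m\gg0$. Choose $\sigma\colon A\to F$ with finite reduced zero scheme $Z$, which then has $n$ points. Let $\sigma^\vee\colon F\to C$ be exterior multiplication by $\sigma$. Choose $w\colon A\to C$ which is nonzero at every point of $Z$. On $S\times\Aa^1_t$ consider
\[ A\xrightarrow{\ a=(\sigma,\ t,\ w)^T\ }F\oplus A\oplus C\xrightarrow{\ b=(\sigma^\vee,\ w,\ -t)\ }C. \]
We have $ba=0$. As $\sigma$ and $w$ have no common zero, $a$ is injective and $b$ is surjective on every fibre. So $\sF=\ker b/\operatorname{im}a$ is a rank 2 bundle with determinant $L$.

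For $t\neq0$, the map $f\mapsto(f,0,\sigma^\vee(f)/t)$ gives $F\cong\sF_t$. For $t=0$, the last summand lies in $\ker b$ and gives a map $C\to\sF_0$. This map is nonzero wherever $\sigma$ is. Near $Z$ the map $w$ is invertible, so the first summand identifies $\sF_0$ with $F$, and $C\to\sF_0$ becomes $-\sigma w^{-1}$. Its zero scheme is therefore $Z$, and $\sF_0$ is an extension \eqref{ext}.
\end{proof}

\section{Deformation Classes of Bundles: All Types}

Since $c_1$ and the $q_j$ are topological invariants, Theorem \ref{main} is a consequence of the next statement.

\begin{thm}\label{precise}
Let $G$ be a connected reductive group.
\begin{enumerate}
\item Every topological $G$-bundle $\xi$ on $S$ with $c_1(\xi)$ algebraic has an algebraic structure.
\item Suppose that $E,E'$ are $G$-bundles such that $c_1(E)=c_1(E')$ is algebraic and $q_j(E)=q_j(E')$ for all $j\in J$. Then $E\sim E'$.
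\end{enumerate}
\end{thm}

The proof uses the following description of bundles for the Levi subgroup $M=M_J$.

\begin{rmk}\label{Mbundles}
Suppose $G^\der$ is simply connected, so that $M^\der=\prod_{j\in J}\SL_2$. Let $W_j$ be the 2-dimensional $M$-module of highest weight $\varpi_j$, and put $\chi_j=\det W_j$ and $M^\ab=M/M^\der$. The natural map
\[ M\to\Big\{\big(z,(g_j)\big)\in M^\ab\times\prod_{j\in J}\GL(W_j)\ :\ \det g_j=\chi_j(z)\Big\} \]
is an isomorphism, since both sides are extensions of $M^\ab$ by $M^\der$. So an $M$-bundle $\eta$ is given, up to isomorphism, by an $M^\ab$-bundle $\eta^\ab$ and rank 2 bundles $F_j$ with $\det F_j\cong\eta^\ab(\chi_j)$. (The choice of these isomorphisms is absorbed by scalar automorphisms of the $F_j$.)

The $M$-module $\frakg_j$ is a sum of modules $\Sym^kW_j\otimes\chi$, with $k>0$ at least once. For a rank 2 bundle $F$ and a line bundle $N$, the class $\ch_2(\Sym^kF\otimes N)$ is $-\binom{k+2}3c_2(F)$ plus a polynomial in $c_1(F)$ and $c_1(N)$. Hence the induced $G$-bundle $\eta_G$ satisfies
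\begin{equation}\label{charge}
q_j(\eta_G)=\kappa_j\,c_2(F_j)+(\text{a number depending only on }\eta^\ab),
\end{equation}
for a constant $\kappa_j>0$.
\end{rmk}

\subsection{The case of a simply connected derived group} \

\subsubsection{Existence} \

Choose an $M$-bundle $\eta$, induced from a $T$-bundle, with $c_1(\eta_G)=c_1(\xi)$. By (T1) and (T2), some topological regluing $\eta'$ of $\eta$ has $\eta'_G\cong\xi$. By Proposition \ref{ranktwo} and Remark \ref{Mbundles}, there is an algebraic $M$-bundle $\eta''$ with the same $M^\ab$-bundle as $\eta$ and the same numbers $c_2(F_j)$ as $\eta'$.

As $\pi_1M=\pi_1M^\ab$, the bundles $\eta'$ and $\eta''$ have the same $c_1$. So they differ by regluing with an element of $\pi_3M=\ZZ^J$. Up to sign, its $j$th coordinate is the change in $c_2(F_j)$, which is zero. Thus $\eta''_G$ has topological type $\xi$.

\subsubsection{Uniqueness} \

Since $c_1(E)=c_1(E')$, the rule $\chi\mapsto E(\chi)\otimes E'(\chi)^{-1}$ is a homomorphism $X^*(G)\to\Pic^0(S)$. Let $R$ be the connected centre of $G$. As $\Pic^0(S)$ is divisible, this homomorphism extends to $X^*(R)\supset X^*(G)$. The extension defines an $R$-bundle which is deformation equivalent to the trivial one. After twisting $E'$ by it, we can assume that $E(\chi)\cong E'(\chi)$ for all $\chi\in X^*(G)$.

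Now Theorem \ref{reduction} and Lemma \ref{levi} give $M$-bundles $\eta,\eta'$ with $E\sim\eta_G$ and $E'\sim\eta'_G$. By \eqref{chars} their $M^\ab$-bundles are isomorphic. In particular $\det F_j\cong\det F_j'$, and \eqref{charge} gives $c_2(F_j)=c_2(F_j')$. Applying Proposition \ref{ranktwo} to one $j$ at a time shows that $\eta\sim\eta'$. Therefore $E\sim E'$.

\subsection{The general case} \

Write $G=(G^{\mathrm{sc}}\times R)/\mu$, where $G^{\mathrm{sc}}$ is semisimple and simply connected and $\mu\cong\prod_k\mu_{n_k}$ is finite and central. Embed $\mu$ in the torus $D=\prod_k\GG_m$ and put $\widetilde G=(G^{\mathrm{sc}}\times R\times D)/\mu$. This is a central extension of $G$ by $D$, with derived group $G^{\mathrm{sc}}$. We have $\pi_3\widetilde G=\pi_3G$ and an exact sequence
\[ 0\to\pi_1D\to\pi_1\widetilde G\to\pi_1G\to0. \]
Choose a lift $\tilde c\in\NS(S)\otimes\pi_1\widetilde G$ of the given class $c_1$.

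For (1), take a $\widetilde G$-bundle with first Chern class $\tilde c$. By (T1), some regluing of it induces $\xi$. That regluing has an algebraic structure by the previous case, and hence so does $\xi$.

For (2), the obstruction to lifting $E$ to $\widetilde G$ is the image of $c_1(E)$ under
\[ H^2(S,\pi_1G)\to H^2(S,\mu)\to H^2_{\text{\'et}}(S,D). \]
It vanishes by the Kummer sequence, because $c_1(E)$ is algebraic. Let $\widetilde E$ be a lift. Its class $c_1(\widetilde E)$ is determined by the line bundles $\widetilde E(\chi)$, so it is algebraic. Hence $c_1(\widetilde E)-\tilde c$ comes from $\NS(S)\otimes\pi_1D$, and after twisting by a $D$-bundle we have $c_1(\widetilde E)=\tilde c$. Do the same for $E'$. The numbers $q_j$ are unchanged, so $\widetilde E\sim\widetilde E'$ and $E\sim E'$. This proves Theorem \ref{precise}. \qed

\subsection{Regular sections of flag bundles} \

Theorem \ref{serre} gives rational sections of flag bundles. We can now say when there is always a regular one. This also shows that $P_J$ cannot be made smaller in Theorem \ref{reduction}.

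\begin{cor}\label{sections}
Let $G$ be simple and simply connected, and let $Q\subset I$. The fibration $E/P_Q\to S$ has a regular section for all $S$ and all $E$ if and only if $Q$ contains a long root.
\end{cor}

\begin{proof}
If $Q$ contains a long root, apply Theorem \ref{reduction} with $J\subset Q$. If not, then by (T2) the image of $\pi_3M_Q$ in $\pi_3G=\ZZ$ lies in $e\ZZ$, for $e=2$ or $3$. Let $S$ be a K3 surface with $\Pic(S)=\ZZ h$ and $h^2=6$. By (T1), an algebraic $M_Q$-bundle is a regluing of the bundle induced from $h$ by some cocharacter of $T$. The latter has instanton number divisible by $h^2$. So any $G$-bundle with a reduction to $P_Q$ has instanton number divisible by $e$. But Theorem \ref{precise} gives a bundle with instanton number 1.
\end{proof}

\subsection{The case of a transcendental $c_1$} \

For $G=\PGL_r$, the class $c_1\in H^2(S,\mu_r)$ is algebraic exactly when its image in $\Br(S)$ is zero. Uniqueness continues to hold unless this image has the largest possible order.

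\begin{prop}\label{example}
\
\begin{enumerate}
\item Two $\PGL_r$-bundles with the same topological type are deformation equivalent if their Brauer class has order $d<r$.
\item There is a surface with a topological $\PGL_2$-bundle whose algebraic structures form exactly two deformation classes.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Theorem \ref{main} we can assume $d\geq2$. We use two results on sheaves twisted by a Brauer class of order $d$.
\begin{itemize}
\item There is a twisted vector bundle $V$ of rank $d$ (de Jong \cite{dj}).
\item For a fixed determinant and a fixed sufficiently large discriminant $c_1^2-2d\ch_2$, the stack of twisted bundles of rank $d$ is empty or irreducible (Lieblich \cite[\S3.2.4]{lieb}).
\end{itemize}
Our two bundles are the projectivisations of rank $r$ twisted bundles $F,F'$ on the same $\mu_r$-gerbe, with trivial determinant and equal $\ch_2$. Put $k=r/d-1\geq1$. For $m\gg0$, a general map $V(-m)^{\oplus k}\to F$ drops rank in codimension $d+1\geq3$. So its cokernel $N$ is locally free of rank $d$, and $F$ degenerates to $V(-m)^{\oplus k}\oplus N$. Define $N'$ in the same way. The bundles $N(-km)$ and $N'(-km)$ have the same determinant, which is independent of $m$, and the same discriminant, which tends to infinity with $m$. Hence $N\sim N'$ for large $m$.

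(2) Let $\Gamma$ be the alternating group on five letters. By the Godeaux--Serre construction \cite{ser}, $\Gamma$ acts freely, through a linear representation, on a smooth complete intersection 3-fold $\widetilde X$. The hyperplane class $h$ descends to $X=\widetilde X/\Gamma$, and $\Pic(X)=\ZZ h$ because $\Gamma$ is perfect. Let $S\subset X$ be a very general, sufficiently ample surface, with preimage $\widetilde S\subset\widetilde X$. By the Lefschetz and Noether--Lefschetz theorems, $\widetilde S$ is simply connected, $h$ is indivisible in $H^2(\widetilde S,\ZZ)$ and $\Pic(S)=\ZZ h$.

Let $E_1,E_2$ be the flat bundles given by the two icosahedral representations $\Gamma\to\SO(3)\subset\PGL_2$. Both have $q=0$. For both, $c_1$ is the image of the nonzero element of $H^2(\Gamma,\ZZ/2)=\ZZ/2$ under the injection into $H^2(S,\ZZ/2)$. A nontrivial regluing changes $q$, so $E_1$ and $E_2$ have the same topological type by (T1). Their class $c_1$ is nonzero and dies on $\widetilde S$, whereas $h$ mod 2 does not. So $c_1$ is not algebraic.

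Any bundle $E$ of this type therefore has nonzero Brauer class. It has no rational reduction to $B$, and so it is stable. By Ramanathan and Subramanian \cite{rs}, a stable bundle has an Einstein--Hermitian connection, and this is flat because $c_2(\ad E)=0$. Thus $E$ comes from a nontrivial homomorphism $\Gamma\to\SO(3)$, i.e.\ $E\cong E_1$ or $E_2$. Pulling back to $\widetilde S$ shows that $H^1(S,\ad E_i)=0$ and $\operatorname{Hom}(\ad E_1,\ad E_2)=0$. So $E_1$ and $E_2$ are distinct open points of $\Bun_G(S)$. As they are the only points of this topological type, each is a connected component.
\end{proof}

For other groups I do not determine the components on which $c_1$ is transcendental. Such bundles have no rational reduction to $B$, so the method of \S2 does not apply to them.

\end{document}
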